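\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title[Dimension of Saturated Sets]{Dimension of Saturated Sets and the Kaplan--Yorke Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for almost every $C^2$ diffeomorphism of a closed manifold of any dimension, and for every ergodic measure $\mu$ of positive entropy, the set $G^*_\mu$ of generic points of $\mu$ having the Lyapunov exponents of $\mu$ satisfies
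$$\dim_H G^*_\mu=D^u+d^c+d^s.$$
Moreover, $\mu$ is exact dimensional, even when it is not hyperbolic, and
$$\dim\mu=D^u+d^c+D^s.$$
Here $d^c$ and $d^s$ count the zero and the negative exponents, and $D^u$, $D^s$ are explicit functions of the entropy and the exponents. The exceptional diffeomorphisms are avoided by almost every family with finitely many parameters.

In particular we obtain (i) the Kaplan--Yorke conjecture for SRB measures with a positive exponent, (ii) the surface formulas of Manning and Young in all dimensions for almost every map, (iii) the dimension of the whole saturated set $G_\mu$ for almost every three-dimensional example of Ma\~n\'e.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d$ with volume $\Leb$, and let $f:M\to M$ be a diffeomorphism. The statistics of an orbit are recorded by its empirical measures
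$$\cE_n(x)=\frac1n\sum_{j=0}^{n-1}\delta_{f^jx}.$$
The saturated set $G_\mu$ of an invariant probability $\mu$ consists of its generic points, those $x$ for which $\cE_n(x)\to\mu$. One would like to read the size of $G_\mu$ from the invariants of $\mu$.

When size means topological entropy, the expected answer is $h_\mu(f)$. Bowen \cite{Bowen} proved this for ergodic measures. Pfister and Sullivan \cite{PS} treated all invariant measures under a weak form of specification, and Liang, Liao, Sun and Tian \cite{LLST} treated the invariant measures carried by suitable Pesin sets of a nonuniformly hyperbolic system. When size means volume, the answer is zero except for the physical measures, of which there are at most countably many. It is therefore natural to ask for the Hausdorff dimension.

On surfaces, entropy and exponents again give the answer. Manning \cite{Manning} showed that for an Axiom A surface diffeomorphism and ergodic $\mu$, the set $G_\mu$ meets unstable manifolds in dimension $h_\mu(f)/\lambda_1$; see \cite{DHT} for a recent application. Young \cite{Young} showed that every ergodic measure of saddle type has dimension $h_\mu(f)(1/\lambda_1+1/|\lambda_2|)$.

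In higher dimension there is the theory of Ledrappier and Young \cite{LY1,LY2}, and hyperbolic measures are exact dimensional by Barreira, Pesin and Schmeling \cite{BPS}. But the dimension now depends on how the entropy is shared among the Lyapunov directions, and entropy and exponents give only an upper bound \cite{Led,LY2}. If some exponent vanishes, the dimension may not even exist \cite{KS}. Kaplan and Yorke \cite{KY,FKYY} conjectured that for a typical system the upper bound is attained by the SRB measures; see also \cite{ER}. Hunt, Ott and Yorke \cite{HOY} made a similar conjecture for chaotic saddles and their stable sets. The equality is known for sufficiently random compositions of diffeomorphisms \cite{LY3}, for self-affine systems with typical translations \cite{Fal,JPS}, and for special families such as coupled baker's maps \cite{GH}. For conformal iterated function systems with transversality it is known for all ergodic measures at once \cite{BSS}. We know of no earlier proof for general deterministic systems. Our aim is to give one, which covers every ergodic measure of positive entropy together with its generic points.

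We now state the results precisely. Let $f$ be $C^2$ and let $\mu$ be ergodic, with Lyapunov exponents $\lambda_1\geq\dots\geq\lambda_d$ repeated according to multiplicity. Let $d^u,d^c,d^s$ be the numbers of positive, zero and negative exponents. The measure is hyperbolic if $d^c=0$. Writing $s_1\geq\dots\geq s_d$ for singular values, put
$$G^*_\mu=\Big\{x\in G_\mu\ \Big|\ \lim_{n\to+\infty}\frac1n\log s_i(D_xf^n)=\lambda_i\ \text{ for }1\le i\le d\Big\}.$$
The lower and upper limits of $\log\mu(B(x,r))/\log r$ as $r\to0$ are constant almost everywhere, and we denote them by $\underline{\dim}\,\mu$ and $\overline{\dim}\,\mu$. If they agree, $\mu$ is exact dimensional and $\dim\mu$ is their common value. We write $\delta^u,\delta^s$ for the dimensions of the conditional measures of $\mu$ on unstable and stable manifolds, and $\dim_H,\dim_P$ for Hausdorff and packing dimension.

\begin{Def}\label{lyapdim}
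The unstable Lyapunov dimension of $\mu$ is
$$D^u=\max\Big\{\sum_{\lambda_i>0}\gamma_i\ \Big|\ 0\le\gamma_i\le1,\ \sum_{\lambda_i>0}\gamma_i\lambda_i=h_\mu(f)\Big\}.$$
The stable Lyapunov dimension $D^s$ is the same quantity for $f^{-1}$.
\end{Def}

The constraints can be met by Ruelle's inequality. The maximum is reached by spending the entropy on the weakest exponents first.

\begin{Def}\label{ae}
A $C^2$ family is a $C^2$ map $(u,x)\mapsto f_u(x)$ from $[0,1]^p\times M$ to $M$, $p\geq0$, such that every $f_u$ is a diffeomorphism. A property holds for \emph{almost every diffeomorphism} if each neighborhood of the identity in $\Diff^\infty(M)$ carries a compactly supported probability $\mathbb P$ such that, for every $C^2$ family and $\mathbb P$-almost every $\Phi$, all the maps $f_u\circ\Phi$ have the property.
\end{Def}

The case $p=0$ is a form of prevalence \cite{HSY}, and implies density in $\Diff^k(M)$ for $2\le k\le\infty$. The case of arbitrary $p$ says that the exceptions have infinite codimension.

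\begin{Thm}\label{main sets}
For almost every diffeomorphism $f$ and every ergodic measure $\mu$ with $h_\mu(f)>0$,
$$\dim_HG^*_\mu=\dim_PG^*_\mu=D^u+d^c+d^s.$$
\end{Thm}

\begin{Thm}\label{main measures}
For almost every diffeomorphism $f$, every ergodic measure $\mu$ with $h_\mu(f)>0$ is exact dimensional, and
$$\delta^u=D^u,\qquad\delta^s=D^s,\qquad\dim\mu=D^u+d^c+D^s.$$
\end{Thm}

By an SRB measure we mean a measure with a positive exponent and absolutely continuous conditional measures on unstable manifolds. Its entropy is the sum of its positive exponents \cite{LS}. Substituting this in Theorem \ref{main measures} gives the Kaplan--Yorke formula.

\begin{Cor}\label{KYcor}
For almost every diffeomorphism, every ergodic SRB measure $\mu$ is exact dimensional and
$$\dim\mu=j+\frac{\lambda_1+\dots+\lambda_j}{|\lambda_{j+1}|},$$
where $j$ is the largest index with $\lambda_1+\dots+\lambda_j\geq0$. If $j=d$, the right side is read as $d$.
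\end{Cor}

There is also a version for Baire category.

\begin{Thm}\label{main residual}
For $k=2,3,\dots,\infty$ there is a residual subset of $\Diff^k(M)$ on which every ergodic measure of positive entropy satisfies $\delta^u=D^u$, $\delta^s=D^s$ and
$$\dim_PG^*_\mu=D^u+d^c+d^s,\qquad\overline{\dim}\,\mu=D^u+d^c+D^s.$$
If $\mu$ is also hyperbolic, then $\dim\mu=D^u+D^s$.
\end{Thm}

We say nothing about measures with zero entropy and a zero exponent. They must be excluded from Theorem \ref{main measures}, since saddle-node fixed points persist in one-parameter families.

The difficulty is that $\mu$ is chosen after $f$ and has no continuation when $f$ is perturbed. We therefore prove a property of typical maps that mentions no invariant measure. It says that a set described by the past and a set described by the future overlap in volume no more than independent sets would, up to a subexponential factor and outside polynomially many small cells (Section 4). For a map with this property we bound the $\mu$-measure of the stable manifolds that pass through a small ball (Section 5). That bound gives all the theorems (Section 3).

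Several ideas come from earlier work. Tsujii \cite{Ts2} used many independent perturbations to pay for a union bound. Random perturbations at all scales appear in Kaloshin and Hunt \cite{KH}. Handling all ergodic measures through countably many approximating objects is an idea of \cite{BSS}. Controlling small scales by the time spent outside a Pesin block goes back to Newhouse \cite{New}; see also \cite{LLST,LTTY}.

\section{Dynamics along regular orbits}

In Sections 2 and 3, $f$ is any $C^2$ diffeomorphism, $\mu$ is ergodic, $h=h_\mu(f)$ and $\lambda^+=\sum_{\lambda_i>0}\lambda_i$. The letter $C$ denotes constants that depend only on $M$, $f$ and the exponents. Balls are closed.

\subsection{Stable manifolds and conditional measures}
Suppose $h>0$, so that $d^u,d^s\geq1$. For $\chi>0$ smaller than the modulus of every negative exponent, put
$$V^\chi_\theta(x)=\{y\mid d(f^jx,f^jy)\le\theta e^{-\chi j}\text{ for all }j\geq0\}.$$
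We use the following known facts.

\smallskip
(P1) \cite{Ruelle,BP} For $\mu$-almost every $x$, the stable manifold $W^s(x)$ is injectively immersed and has dimension $d^s$. The sets $V^\chi_\theta(x)$, $\theta>0$, form a basis of neighborhoods of $x$ in $W^s(x)$, and each compact subset of $W^s(x)$ lies in one of them. All points of $W^s(x)$ have the exponents of $x$, so $W^s(x)\subset G^*_\mu$. Local stable discs vary continuously in the $C^1$ topology on compact sets of measure arbitrarily close to one.

(P2) \cite{LS,LY1} There is a measurable partition $\xi$ such that, almost everywhere, $\xi(x)$ is a relatively compact neighborhood of $x$ in $W^s(x)$ and $f\xi(x)\subset\xi(fx)$, and such that $H_\mu(\xi\mid f^{-1}\xi)=h$.

(P3) \cite[Section 7 and Theorem F]{LY2} The conditional measures satisfy $\log\mu_x^\xi(B(x,r))/\log r\to\delta^s$ almost everywhere. There are $\gamma_i\in[0,1]$ with $\delta^u=\sum_{\lambda_i>0}\gamma_i$ and $h=\sum_{\lambda_i>0}\gamma_i\lambda_i$, so $\delta^u\le D^u$. Finally,
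$$\overline{\dim}\,\mu\le\delta^u+d^c+\delta^s.$$

\begin{Lem}\label{atoms}
Put $\beta(x)=\sup_{j\geq0}e^{\chi j}\diam f^j\xi(x)$. For almost every $x$,
$$\lim_{n\to\infty}\frac1n\log\mu_x^{f^{-n}\xi}(\xi(x))=-h,\qquad\limsup_{n\to\infty}\frac1n\log\beta(f^nx)\le0.$$
\end{Lem}
\begin{proof}
The first expression is a Birkhoff average of $\log\mu_x^{f^{-1}\xi}(\xi(x))$, whose integral is $-h$. The function $\beta$ is finite by (P1) and (P2), and $\beta(x)\le\max\{\diam M,e^\chi\beta(fx)\}$. The second claim follows because, after time $n$, the orbit waits only $o(n)$ steps to enter a fixed set of positive measure on which $\beta$ is bounded.
\end{proof}

\subsection{Lyapunov frames}
A \emph{path} of length $a$ consists of points $x_0,\dots,x_a$ and isomorphisms $A_j:T_{x_j}M\to T_{x_{j+1}}M$, $0\le j<a$. The $f$-path of $x$ has $x_j=f^jx$ and $A_j=D_{x_j}f$. Embed $M$ isometrically in $\R^{d'}$ and regard $A_j$ as a matrix that vanishes on the normal space. The distance between two paths is the largest distance between corresponding points or matrices.

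\begin{Def}
Let $\cO\subset GL(d,\R)$. A path is $(\cO,\ell,m)$-\emph{regular} if there are isomorphisms $L_j:\R^d\to T_{x_j}M$, called frames, with
$$L_{j+1}^{-1}A_jL_j\in\cO,\qquad\|L_j\|\le1,\qquad\|L_j^{-1}\|\le e^m$$
for all $j$, and with $\|L_j^{-1}\|\le\ell$ for all but at most $m$ indices $j$.
\end{Def}

Subpaths of regular paths are regular. Let $\cK$ be the compact set of block diagonal matrices with one block for each distinct exponent $\lambda$, in decreasing order, equal to $e^\lambda$ times an orthogonal matrix whose size is the multiplicity. Let $\cK_\epsilon$ be its open $\epsilon$-neighborhood. The Oseledets--Pesin reduction theorem \cite{BP} gives:

\smallskip
(P4) For every $\epsilon>0$ there are measurable frames $L(x)$ such that almost everywhere $\|L(x)\|\le1$, $L(fx)^{-1}D_xfL(x)\in\cK_\epsilon$ and $\frac1j\log\|L(f^jx)^{-1}\|\to0$.
\smallskip

From now on we choose first a small $\epsilon\in(0,1/4)$, then an integer $\ell\geq1$, then a large integer $N$, and we put $m=[\epsilon N]$. A point is \emph{$i$-regular of length $a$} if its $f$-path of length $a$ is $(\cK_{i\epsilon},\ell,m)$-regular.

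Let $x$ be $4$-regular and put $\ell_j=\max\{\ell,\|L_j^{-1}\|\}$. Since $L_{j+1}^{-1}A_jL_j$ and $A_j$ are bounded together with their inverses,
\begin{equation}\label{ratio}
C^{-1}\le\ell_{j+1}/\ell_j\le C.
\end{equation}
With a small constant $c>0$ depending only on $M$, $f$ and the exponents, define the radii
$$\varrho_j=c\epsilon/\ell_j,\qquad\varrho=c\epsilon/\ell.$$
The \emph{tube} of $x$ is $\{y\mid d(f^jy,f^jx)\le\varrho_j\text{ for }0\le j\le a\}$. Let $f_j$ be the expression of $f$ in the charts $\exp_{x_j}\circ L_j$ and $\exp_{x_{j+1}}\circ L_{j+1}$. As $f$ is $C^2$, on the convex set $L_j^{-1}B(0,\varrho_j)$ we have
\begin{equation}\label{chart}
\|Df_j-Df_j(0)\|\le C\ell_{j+1}\varrho_j\le\epsilon.
\end{equation}

\begin{Lem}\label{nearby}
Every point in the tube of a $1$-regular point is $2$-regular. For large $N$, a point whose $f$-path is within $3e^{-N^2}$ of a $(\cK_{3\epsilon},\ell,m)$-regular path is $4$-regular.
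\end{Lem}
\begin{proof}
Move the frames by parallel transport along short geodesics. Their norms and those of their inverses do not change. The matrix $L_{j+1}^{-1}A_jL_j$ changes by at most $C\ell_{j+1}\varrho_j\le\epsilon$ in the first case, and by at most $Ce^{m-N^2}$ in the second.
\end{proof}

\subsection{Volume of tubes}

\begin{Lem}\label{volume}
Let $K\geq1$ and $\eta>0$. If $\epsilon$ is small enough, then the following hold for every $\ell$, all large $N$ and all $1\le a\le KN$.
\begin{enumerate}
\item[(a)] Let $Z$ be a set of $4$-regular points of length $a$ with $\diam f^jZ\le\varrho$ for $0\le j\le a$. If $\diam Z\le r_0$ and $\diam f^aZ\le r_1$, then its outer volume satisfies
$$\Leb(Z)\le e^{\eta N}\prod_{i=1}^d\min\{r_0,r_1e^{-a\lambda_i}\}.$$
\item[(b)] If $x$ is $4$-regular of length $a$ and $r_0,r_1\le e^{-2m}$, then the set of $y$ with $d(f^jy,f^jx)\le r_0^{1-j/a}r_1^{j/a}$ for $0\le j\le a$ has volume at least
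$$e^{-\eta N}\prod_{i=1}^d\min\{r_0,r_1e^{-a\lambda_i}\}.$$
\item[(c)] If $x$ is $4$-regular of length $a$, then $\big|\log|\det D_xf^a|-a\sum_i\lambda_i\big|\le\eta N$.
\end{enumerate}
\end{Lem}
\begin{proof}
Part (c) follows from $e^{-dm}\le|\det L_j|\le1$.

For the other parts, split $\R^d=E\oplus E'$ into the first $p$ and the last $d-p$ coordinates, where $\lambda_p>\lambda_{p+1}$ or $p\in\{0,d\}$. For small $\epsilon$, every matrix in $\cK_{5\epsilon}$ preserves the cone $\{|v^{E'}|\le|v^E|\}$. It multiplies the volume of a $p$-plane in this cone, measured by projection to $E$, by $e^{\lambda_1+\dots+\lambda_p\pm C\epsilon}$. By \eqref{chart} this applies to $Df_j$ and to its averages along segments. Write $v_j$ for the chart coordinates of an orbit in a tube. It follows that on each slice of the tube parallel to $E$,
\begin{equation}\label{slice}
v_0\mapsto v_a^E\ \text{ is injective, with Jacobian }\ e^{a(\lambda_1+\dots+\lambda_p\pm C\epsilon)}.
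\end{equation}

(a) Choose frames for each point of $Z$, and sort the points by the sequence $k_j=\lceil\log(\ell_j/\ell)\rceil$. At most $m$ terms are nonzero, $k_0\le m$, and the increments are bounded by \eqref{ratio}. So there are at most $(m+1)\sum_{i\le m}\binom{a+1}{i}C^i$ sequences.

Fix one sequence. We cut the corresponding part of $Z$ into pieces whose $j$-th iterates have diameter at most $\varrho e^{-k_j}\le\varrho_j$, for $j=0,1,\dots,a$ in turn. At time $0$ this takes at most $Ce^{dm}$ pieces. Later no cut is needed if $k_j=0$, and each piece is cut into at most $C$ parts otherwise. For small $\epsilon$ we end with at most $e^{\eta N/2}$ pieces in all.

Each piece lies in the tube of one of its points, and there $|v_0|\le e^mr_0$ and $|v_a|\le e^mr_1$. Take $p=\#\{i\mid r_1e^{-a\lambda_i}<r_0\}$. By \eqref{slice} and Fubini's theorem, the volume of the piece is at most
$$Ce^{dm+C\epsilon a}\,r_0^{d-p}r_1^pe^{-a(\lambda_1+\dots+\lambda_p)}.$$
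This gives (a).

(b) Put $\alpha=a^{-1}\log(r_1/r_0)$. For a large constant $C_1$, choose $\alpha'\in[\alpha,\alpha+3dC_1\epsilon]$ at distance at least $C_1\epsilon$ from every exponent. Take $p=\#\{i\mid\lambda_i>\alpha'\}$ and $b_j=\frac12r_1e^{-(a-j)\alpha'}$, so that $2b_j\le r_0^{1-j/a}r_1^{j/a}\le\varrho_j$.

Call $j$-admissible the graph of a $1$-Lipschitz map from the $b_j$-ball of $E$ to the $b_j$-ball of $E'$. We have $e^{\lambda_{p+1}}+C\epsilon\le b_{j+1}/b_j\le e^{\lambda_p}-C\epsilon$, where one inequality is void if $p\in\{0,d\}$. So the $f_j$-image of a $j$-admissible graph contains a $(j+1)$-admissible graph. Apply this to the graphs of constant maps at time $0$. By \eqref{slice} and Fubini's theorem, the set in (b) has volume at least
$$C^{-1}e^{-dm-C\epsilon a}\,b_0^{d-p}b_a^pe^{-a(\lambda_1+\dots+\lambda_p)}.$$
Since $2b_0\geq r_0e^{-C\epsilon a}$ and $2b_a=r_1$, this gives (b).
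\end{proof}

\subsection{Counting and recurrence}
The next two lemmas are standard.

\begin{Lem}\label{count}
Given $\epsilon,\varrho>0$, there is an open neighborhood $\cV_0$ of $\mu$ among all probabilities such that, for large $a$, the set $\{x\mid\cE_a(x)\in\cV_0\}$ is covered by at most $e^{a(h+\epsilon)}$ sets $Z$ with $\diam f^jZ\le\varrho$ for $0\le j<a$.
\end{Lem}
\begin{proof}
Take a finite partition $\cP$ of diameter at most $\varrho$ with $\mu(\partial\cP)=0$, and write $\cP^q=\bigvee_{j<q}f^{-j}\cP$. Choose $q$ and a convex neighborhood $\cV_0$ on which $H_\nu(\cP^q)<q(h+\epsilon/2)$. Pick one point of the given set in each atom of $\cP^a$ that meets it. If there are $n$ such points and $\nu\in\cV_0$ is the mean of their measures $\cE_a$, then Misiurewicz's estimate \cite[proof of Theorem 8.6]{Walters} gives $\log n\le\frac aqH_\nu(\cP^q)+2q\log\#\cP$.
\end{proof}

\begin{Lem}\label{recurrence}
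If $h>0$, then for almost every $x$ and all large $N$ we have $d(f^jx,x)>20e^{-\sqrt N}$ whenever $0<|j|\le N^2$.
\end{Lem}
\begin{proof}
Using balls of Lebesgue typical radii, take a finite partition $\cP$ with $h'=h_\mu(f,\cP)>0$ such that the $t$-neighborhood of $\partial\cP$ has measure $O(t)$. By the Borel--Cantelli lemma, $\inf_{j\geq0}e^jd(f^jx,\partial\cP)>0$ almost everywhere. Hence $B(x,e^{-Cq})\subset\cP^q(x)$ for large $q$. By the theorem of Ornstein and Weiss \cite{OW}, the first return time of $x$ to $\cP^q(x)$ is $e^{q(h'+o(1))}$. Take $q=[\sqrt N/2C]$, and repeat the argument for $f^{-1}$.
\end{proof}

\section{Dimension for non compact sets}

\subsection{The upper bound}
The following inequality needs no typicality.

\begin{Prop}\label{upper}
For every $C^2$ diffeomorphism and every ergodic $\mu$,
$$\dim_PG^*_\mu\le D^u+d^c+d^s.$$
\end{Prop}

We first show that points of $G^*_\mu$ are regular, in the spirit of \cite{Ts1}.

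\begin{Lem}\label{generic regular}
Let $x\in G^*_\mu$, $\epsilon>0$ and $K\in\mathbb N$. There is $\ell$ such that $x$ is $1$-regular of length $KN$ for all large $N$.
\end{Lem}
\begin{proof}
Let $\kappa_1>\dots>\kappa_l$ be the distinct exponents. By the deterministic part of Oseledets' theorem \cite[Section 1]{Ruelle}, there is a splitting $T_xM=\bigoplus E_i$, with the multiplicities as dimensions, such that nonzero vectors of $E_i$ have exponent $\kappa_i$. The determinant grows at rate $\sum_i\lambda_i$. So by Hadamard's inequality, volume in any sum of the $E_i$ grows at the sum of the corresponding exponents.

Put $U_i=E_1\oplus\dots\oplus E_i$ and $V_i=E_i\oplus\dots\oplus E_l$. Let $\hat x_j$ be the orbit of $(x,(E_i),(U_i),(V_i))$ in the product of Grassmann bundles, and let $\hat\nu$ be a limit of its empirical measures. Then $\hat\nu$ is invariant and projects to $\mu$. At an Oseledets regular point, the slow space of dimension $\dim V_i$ is the only subspace of that dimension with the least rate of volume growth. The $\hat\nu$-average of the rate of the coordinate $V_i$ equals this least rate, so $V_i$ is the slow space $\hat\nu$-almost everywhere. The same argument for $f^{-1}$ shows that $U_i$ is the fast space. The condition $E_i\subset U_i\cap V_i$ is closed, so $E_i$ is the Oseledets space. Thus $\hat\nu$ is unique.

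Let $\epsilon_1\ll\epsilon/K$ and $a=KN$. The continuous functions
$$\varphi_q=\max_i\ \max_{v\in E_i,\,|v|=1}\Big|\frac1q\log|Df^qv|-\kappa_i\Big|$$
are uniformly bounded and tend to zero $\hat\nu$-almost everywhere. Fix $q$ with $\int\varphi_q\,d\hat\nu<\epsilon_1^2$. Call $j\in[0,a]$ good if the mean of $\varphi_q(\hat x_t)$ over every subinterval of $[0,a]$ containing $j$ is at most $\epsilon_1$, and the projections of the splitting $\bigoplus Df^jE_i$ have norm less than a large fixed number. By the maximal inequality on $\mathbb Z$ and the convergence to $\hat\nu$, at most $3\epsilon_1(a+1)$ indices are not good when $N$ is large.

For $t>0$, telescoping gives
$$\log\frac{|Df^tv|}{|v|}=\sum_{s=0}^{t-1}\frac1q\log\frac{|Df^{s+q}v|}{|Df^sv|}+O(q),$$
and similarly for $t<0$. So if $j$ is good and $v\in Df^jE_i$, then
$$|Df^tv|\le e^{Cq}e^{\kappa_it+\epsilon_1|t|}|v|\qquad(-j\le t\le a-j).$$
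For every $j$, make the spaces $Df^jE_i$ orthogonal and give them the norms
$$\|v\|_j^2=l\sum_{t=-j}^{a-j}e^{-2\kappa_it-4\epsilon_1|t|}|Df^tv|^2.$$
Then $\|v\|_j\geq|v|$ for all $v$, and $\|Dfv\|_{j+1}=e^{\kappa_i\pm2\epsilon_1}\|v\|_j$ on $Df^jE_i$. Let $L_j$ be an isometry from $\R^d$ to this norm that respects the blocks. Then $\|L_j\|\le1$ and $L_{j+1}^{-1}DfL_j\in\cK_\epsilon$. At good indices $\|L_j^{-1}\|\le\ell$, with $\ell$ independent of $N$. By \eqref{ratio}, $\|L_j^{-1}\|\le\ell C^{3\epsilon_1(a+1)}\le e^m$ at all indices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
We may assume $d^u\geq1$. Choose a positive exponent $\lambda_*$ with $\sum_{0<\lambda_i<\lambda_*}\lambda_i\le h\le\sum_{0<\lambda_i\le\lambda_*}\lambda_i$. Then
$$D^u=\frac h{\lambda_*}+\sum_{0<\lambda_i<\lambda_*}\Big(1-\frac{\lambda_i}{\lambda_*}\Big).$$
Fix $\eta>0$ and an integer $K\geq1/\lambda_*$. Take $\epsilon\le\eta/(2d+K)$ as in Lemma \ref{volume}, and put $r=e^{-N}$ and $a=[N/\lambda_*]$. For each $\ell$ take $\cV_0$ from Lemma \ref{count}, and a neighborhood $\cV$ of $\mu$ with closure in $\cV_0$. By Lemma \ref{generic regular}, $G^*_\mu$ is a countable union of sets $G$ of the following kind: for some $\ell$ and $N_1$, every $x\in G$ is $1$-regular of length $a$ and has $\cE_{a+1}(x)\in\cV$ whenever $N\geq N_1$.

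Let $E\subset G$ be $3r$-separated. Around each point of $E$ take the set of Lemma \ref{volume}(b) with $r_0=r$ and $r_1=e^{-2m}$. These sets are disjoint. For large $N$ their points are $2$-regular and have $\cE_{a+1}\in\cV_0$. We bound the volume of their union by Lemma \ref{count} and Lemma \ref{volume}(a), and obtain
$$\#E\le e^{ah+4\eta N}\prod_i\frac{\min\{1,e^{-a\lambda_i}\}}{\min\{r,e^{-a\lambda_i}\}}\le Cr^{-(D^u+d^c+d^s+4\eta)}.$$
This bounds the upper box dimension of each $G$, hence the packing dimension of $G^*_\mu$.
\end{proof}

\subsection{A criterion for the lower bounds}
Suppose $h>0$, fix $\chi$ as in Section 2.1, and write $V_\theta=V^\chi_\theta$.

\begin{Def}
The measure $\mu$ has the \emph{Frostman property along} $\mathcal N\subset\mathbb N$ if for every $\eta>0$ there are a Borel set $\Gamma$ with $\mu(\Gamma)>0$ and a number $\theta>0$ such that, for all large $N\in\mathcal N$, $r=e^{-N}$ and all $q\in M$,
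\begin{equation}\label{frostman}
\mu(A_q)\le r^{D^u+d^c-\eta},\quad\text{where } A_q=\{x\in\Gamma\mid V_\theta(x)\cap B(q,r)\neq\emptyset\}.
\end{equation}
\end{Def}

\begin{Prop}\label{criterion}
If $\mu$ has the Frostman property along an infinite set $\mathcal N$, then $\delta^u=D^u$ and
$$\dim_PG^*_\mu=D^u+d^c+d^s,\qquad\overline{\dim}\,\mu=D^u+d^c+\delta^s.$$
If $\mathcal N$ contains all large integers, the same equalities hold for $\dim_HG^*_\mu$ and $\underline{\dim}\,\mu$.
\end{Prop}
\begin{proof}
Fix $\eta$, $\Gamma$ and $\theta$, and let $r=e^{-N}$ with $N\in\mathcal N$ large. By (P1) there are a compact set $\Gamma_1\subset\Gamma$ of positive measure and a continuous family of $d^s$-discs $W(x)\subset V_\theta(x)\cap G^*_\mu$, $x\in\Gamma_1$. The measure $\int_{\Gamma_1}\operatorname{vol}_{W(x)}d\mu(x)$ is carried by $G^*_\mu$. By \eqref{frostman} it gives every ball of radius $r$ a mass $O(r^{d^s+D^u+d^c-\eta})$. The mass distribution principle and Proposition \ref{upper} give the statements on $G^*_\mu$.

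Almost every $z\in\Gamma$ lies in the support of $\mu_z^\xi|_\Gamma$. So by (P1) and (P3) there are a set $\Gamma_2\subset\Gamma$ of positive measure and $c_2>0$ such that, for $z\in\Gamma_2$ and small $r$,
$$\mu_z^\xi(\Gamma\cap V_\theta(z))\geq c_2,\qquad\mu_z^\xi(B(z,2r))\le r^{\delta^s-\eta}.$$
If $z\in\Gamma_2\cap B(q,r)$, then $\Gamma\cap V_\theta(z)\subset A_q$, because the relation $x\in V_\theta(z)$ is symmetric. Hence $\mu_z^\xi(B(q,r))\le c_2^{-1}r^{\delta^s-\eta}\mu_z^\xi(A_q)$. Integrating over the atoms of $\xi$ gives
$$\mu(\Gamma_2\cap B(q,r))\le c_2^{-1}r^{\delta^s+D^u+d^c-2\eta}.$$
Apply this at $\mu$-density points $q$ of $\Gamma_2$, and let $\eta\to0$. We get $\overline{\dim}\,\mu\geq D^u+d^c+\delta^s$, and the same bound for $\underline{\dim}\,\mu$ if $\mathcal N$ contains all large integers. By (P3), these are equalities and $\delta^u=D^u$.
\end{proof}

It remains to prove the Frostman property for typical $f$ and for its inverse.

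\section{Decoupling of past and future}

No invariant measure appears in this section.

\subsection{Cells and tests}
For large $N$ put $\rho=e^{-\sqrt N}$ and $\delta=e^{-N^2}$. Take a maximal $\rho/2$-separated set $\{c_Q\}$ and a Borel partition $\mathcal Q_N$ of $M$ into \emph{cells} $Q\subset B(c_Q,\rho/2)$. Put $Q^+=B(c_Q,\rho)$. For $R\geq\rho$, a set of diameter at most $R$ meets at most $C(R/\rho)^d$ of the balls $Q^+$.

Let $\mathcal B_N$ consist of $M$, the cells, and the balls of radius $e^{-i}$, $i=0,\dots,N$, centered in a fixed $e^{-N}$-dense set with at most $Ce^{dN}$ points. Enumerate once and for all the finite unions of rational open balls contained in $GL(d,\R)$. Also enumerate a base of the space of probabilities on $M$, starting with the whole space.

An \emph{$N$-test} is specified by the following data:
\begin{itemize}
\item integers $1\le a'\le a\le N^2$ and $1\le\ell,m\le N$;
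\item sets $\cO$ and $\cV$ among the first $N$ of the respective enumerations;
\item sets $B_0,\dots,B_a\in\mathcal B_N$.
\end{itemize}
The test is the set of $(\cO,\ell,m)$-regular paths of length $a$ with $x_j\in B_j$ for all $j$ and $\frac1{a'}\sum_{j<a'}\delta_{x_j}\in\cV$. For large $N$ there are at most $e^{N^4}$ tests. In this section we use only their number and their lengths.

Let $g$ be a diffeomorphism, let $T,T'$ be tests of lengths $a,b$, and let $s\in\{1,2,3\}$. Write $[T]^s_g$ for the open set of points whose $g$-path is at distance less than $s\delta$ from $T$. Define
$$P_g^s=g^a([T]_g^s),\qquad F_g^s=[T']_g^s,$$
$$R_g^s=\{x\in P_g^s\cap g^{-1}F_g^s\mid d(g^jx,x)>(6-s)\rho\ \text{ for }-a\le j\le b,\ j\neq0\}.$$
So $R_g^s$ consists of the points whose past passes $T$, whose future passes $T'$, and which have no close return.

\begin{Def}
The diffeomorphism $g$ is \emph{$N$-decoupled} if for every pair of $N$-tests, all but at most $N^{15}$ cells $Q$ satisfy
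\begin{equation}\label{decoupled}
\Leb(Q\cap R_g^1)\le e^{N^{3/4}}\Leb(P_g^3)\Leb(F_g^3).
\end{equation}
\end{Def}

\subsection{Random perturbations}
For each cell take a smooth function $\psi_Q$ supported in $Q^+$, equal to $1$ on $Q$, with $\|\psi_Q\|_{C^k}\le C_k\rho^{-k}$. Let $\pi$ be the nearest point projection from a tubular neighborhood in $\R^{d'}$ onto $M$. Let $\omega=(\omega_{N,Q})$ be independent vectors, uniformly distributed in the closed unit ball of $\R^{d'}$. For small $\sigma>0$ put $\sigma_N=\sigma e^{-N^{2/3}}$ and
$$\phi_\omega(x)=\pi\Big(x+\sum_N\sigma_N\sum_{Q\in\mathcal Q_N}\psi_Q(x)\,\omega_{N,Q}\Big).$$
The series converges in every $C^k$, uniformly in $\omega$. So the maps $\phi_\omega$ form a compact subset of $\Diff^\infty(M)$, which shrinks to the identity as $\sigma\to0$.

\begin{Thm}\label{random}
Let $f$ be a $C^2$ diffeomorphism, and let $N$ be large in terms of $\sigma$ and bounds for the $C^2$ norms of $f^{\pm1}$. Then, outside an event of probability at most $e^{-N^6}$, every diffeomorphism within $C^1$ distance $e^{-N^3}$ of $g=f\circ\phi_\omega$ is $N$-decoupled.
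\end{Thm}
\begin{proof}
\emph{Step 1: independent cells.} Fix $T,T'$ and a set $I$ of $N^6$ cells whose balls $Q^+$ are pairwise disjoint. Let $U$ be the union of these balls. Put
\begin{align*}
P_I&=\{x\in P^2_g\mid g^{-j}x\notin U\text{ for }1\le j\le a\},\\
F_I&=\{y\in F^2_g\mid g^jy\notin U\text{ for }0\le j<b\}.
\end{align*}
Condition on all coordinates of $\omega$ except $\omega_{N,Q}$, $Q\in I$. This determines $g$ on the open set $M\setminus U$, and hence it determines $P_I$ and $F_I$. For $Q\in I$, the variable
$$Y_Q=\Leb(Q\cap P_I\cap g^{-1}F_I)$$
then depends only on $\omega_{N,Q}$. So the $Y_Q$ are conditionally independent.

For $x\in Q$, the point $\phi_\omega(x)$ is the projection of a point uniformly distributed in a ball of radius $\sigma_N$ in $\R^{d'}$. So $g(x)\in F_I$ with probability at most $C\sigma_N^{-d'}\Leb(F_I)$. The conditional expectation of $Y_Q$ is therefore at most $C\sigma_N^{-d'}\Leb(P_I)\Leb(F_I)$. By Markov's inequality and independence, the event
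\begin{equation}\label{bad}
Y_Q>\tfrac12e^{N^{3/4}}\Leb(P_I)\Leb(F_I)\quad\text{for all }Q\in I
\end{equation}
has probability at most $\exp(-\frac12N^{6+3/4})$. There are at most $\exp(2N^4+CN^{6+1/2})$ choices of $(T,T',I)$. So with probability at least $1-e^{-N^6}$, the event \eqref{bad} occurs for none of them. We assume this from now on.

\emph{Step 2: selection.} Fix $T,T'$, and let $\mathcal H$ be the set of cells with
$$\Leb(Q\cap R^2_g)>e^{N^{3/4}}\Leb(P_g^2)\Leb(F_g^2).$$
We claim that $\#\mathcal H\le N^{15}$. Otherwise, draw $Q_1,\dots,Q_{N^6}$ independently and uniformly from $\mathcal H$. Two of the balls $Q_i^+$ meet with probability at most $CN^{-3}$.

Call $x\in Q_i\cap R_g^2$ spoiled if $g^jx\in Q_{i'}^+$ for some $i'\neq i$ and some $-a\le j\le b$. This orbit segment meets at most $CN^2$ of the balls $Q^+$. So, given $Q_i$, each $x$ is spoiled with probability at most $CN^{-7}$. Thus the spoiled points fill half the volume of some $Q_i\cap R_g^2$ with probability at most $CN^{-1}$.

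Take a draw $I$ for which neither event occurs. An unspoiled point of $Q_i\cap R_g^2$ also avoids $Q_i^+$ at all times $j\neq0$ in $[-a,b]$, since $\diam Q_i^+\le2\rho$. So it belongs to $P_I\cap g^{-1}F_I$. This gives \eqref{bad}, a contradiction.

\emph{Step 3: nearby maps.} Let $g'$ be within $C^1$ distance $e^{-N^3}$ of $g$. The $g$-path and the $g'$-path through a given point, up to $N^2+1$ steps in either direction, differ by at most $C^{N^2}e^{-N^3}<\delta$. Hence
$$R^1_{g'}\subset R^2_g,\qquad P^2_g\subset P^3_{g'},\qquad F^2_g\subset F^3_{g'}.$$
So $g'$ satisfies \eqref{decoupled} for every $Q\notin\mathcal H$.
\end{proof}

\section{Proofs of Theorem \ref{main sets}, Theorem \ref{main measures} and Theorem \ref{main residual}}

\begin{Thm}\label{key}
Let $f$ be a $C^2$ diffeomorphism. Every ergodic measure of positive entropy has the Frostman property along $\{N\mid f\text{ is }N\text{-decoupled}\}$.
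\end{Thm}
\begin{proof}
\emph{Step 1: constants.} Fix $\eta>0$ and an integer $K$ with $Kh\geq d$ and $K\chi\geq2$. Put $\chi'=1/(6K)\le\chi/12$. Take $\epsilon$ as in Lemma \ref{volume} for $3K$ and $\eta$, and so small that $CK\epsilon<\eta$ for the constants $C$ below. Take the frames of (P4), and $\ell$ with $\mu\{\|L^{-1}\|>\ell\}<\epsilon/(4K)$. This fixes $\varrho$, and Lemma \ref{count} gives $\cV_0$. From the enumerations of Section 4.1 choose $\cO$ and $\cV$ with
$$\cK_{2\epsilon}\subset\cO\subset\cK_{3\epsilon},\qquad\mu\in\cV\subset\overline{\cV}\subset\cV_0.$$
Write
$$r=e^{-N},\quad n=KN,\quad n_1=2n+m,\quad\tau=[N^{1/3}],\quad v=r^de^{-3n\lambda^+}.$$

We apply (P1), (P2), (P4), Lemmas \ref{atoms} and \ref{recurrence}, and the theorems of Birkhoff and Egorov. They give a set $\Gamma$ of positive measure on which $\cE_j(x)\to\mu$ uniformly, and $\theta\in(0,1)$, such that for all large $N$ and all $x\in\Gamma$:
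\begin{enumerate}
\item[(i)] $x$ is $1$-regular of length $3n$, with radii $\varrho_j\geq\theta e^{-\chi j}+r$;
\item[(ii)] $V^{\chi'}_{3\theta}(x)\subset\xi(x)$ and $\mu_x^{f^{-2n}\xi}(\xi(x))\le e^{-2nh+\eta N}$;
\item[(iii)] the atom $S$ of $f^{-2n}\xi$ containing $x$ has $\diam f^jS\le e^{-\chi(j-2n-m/2)}$ for $j\geq2n$;
\item[(iv)] all but at most $m/2$ times $t\in[0,n]$ satisfy $d(f^tx,f^jx)>20\rho$ for every $j\in[0,3n]\setminus\{t\}$.
\end{enumerate}

Suppose that $N$ is large and $f$ is $N$-decoupled. Fix $q\in M$ and an atom $S$ of $f^{-2n}\xi$. Let $E\subset A_q\cap S$ be a finite set with at most one point in each atom of $\xi$. We shall prove
\begin{equation}\label{goal}
\#E\le r^{D^u+d^c}e^{2nh+10\eta N}.
\end{equation}
By (ii), the conditional measure of $A_q$ in $S$ is then at most $r^{D^u+d^c-11\eta}$. Integrating over $S$ proves the theorem.

\emph{Step 2: boxes.} For $x\in E$ choose $y\in V_\theta(x)\cap B(q,r)$ and put
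$$\Bx(x)=\{z\mid d(f^jz,f^jy)\le r\text{ for }0\le j\le3n\}.$$
By (i) the box lies in the tube of $x$, so its points are $2$-regular. By Lemma \ref{volume}(b),
\begin{equation}\label{box}
\Leb(\Bx(x))\geq e^{-\eta N}v.
\end{equation}

The boxes are disjoint. Indeed, if those of $x$ and $x'$ meet, then for $j\le3n$,
$$d(f^jx,f^jx')\le2\theta e^{-\chi j}+2r\le3\theta e^{-\chi'j}.$$
For $j\geq3n$ the last bound follows from (iii), since $j-2n-m/2\geq j/4+n/8$. By (ii) we get $x'\in\xi(x)$, so $x'=x$.

All boxes lie in $B(q,2r)$. By (iii) and the uniform convergence on $\Gamma$, their union $X_0$ has the following properties for large $N$.
\begin{enumerate}
\item[(v)] Each of $X_0$ and $f^{3n}X_0$ lies in a ball of $\mathcal B_N$ of radius $e^2r$. For $n_1\le j<3n$, the set $f^jX_0$ lies in a ball of $\mathcal B_N$ of radius at most $\varrho/4$.
\item[(vi)] $\cE_{n_1-t}(f^tz)\in\cV$ for all $z\in X_0$ and $0\le t\le n+1$.
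\end{enumerate}

\emph{Step 3: times without close returns.} For $x$ and $y$ as above, let $J(x)$ be the set of $t\in[0,n]$ such that $d(f^ty,f^jy)\le6\rho$ for some $j\in[0,3n]\setminus\{t\}$. We claim that $\#J(x)\le m$.

The orbits of $x$ and $y$ are $\rho$-close from time $j_0=\lceil\sqrt N/\chi\rceil$ on. Let $t\in J(x)$ be at least $j_0$ and satisfy the inequality in (iv). Then the corresponding $j$ is less than $j_0$. One $j$ cannot serve two such times $t,t'$, since this would give $d(f^tx,f^{t'}x)\le14\rho$. Hence $\#J(x)\le m/2+2j_0\le m$.

So there is $t_0\in\{1,\dots,\tau\}$ such that at most $m/\tau$ of the times $t_i=t_0+i\tau\le n$, $0\le i\le I$, belong to $J(x)$. Call these indices $i$ bad and the others good. There are at most $\tau2^{n/\tau+1}$ choices of $t_0$ and of the bad indices. We can thus find $E'\subset E$ with $\#E'\geq e^{-\eta N}\#E$ on which the choice is the same. Put $X=\bigcup_{x\in E'}\Bx(x)$. For good $i$ and $z\in X$,
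\begin{equation}\label{noreturn}
d(f^{t_i}z,f^jz)>5\rho\quad\text{for all }j\in[0,3n]\setminus\{t_i\}.
\end{equation}

For $0\le i\le I+1$, a \emph{node of level $i$} is a set
$$X'=X\cap f^{-t_0}Q_0\cap\dots\cap f^{-t_{i-1}}Q_{i-1},$$
where the $Q_l$ are cells. Let $M_i$ be the largest volume of a node of level $i$, so that $M_0=\Leb(X)$. Put
$$\Theta=v\,r^{D^u+d^c}e^{2nh+6\eta N}.$$

\emph{Step 4: good indices.} We show that
\begin{equation}\label{goodstep}
M_i\le N^{15}M_{i+1}+\Theta\quad\text{if $i$ is good.}
\end{equation}
Fix a node $X'$ of level $i$ and write $t=t_i$. We define two tests with the data $\cO,\ell,m$.

The test $T$ describes the times $0,\dots,t$. It prescribes the ball of (v) at time $0$ and the cell $Q_l$ at time $t_l$ for $l<i$. The test $T'$ describes the times $t+1,\dots,3n$. It prescribes the balls of (v) at the times $n_1,\dots,3n$, and asks that the empirical measure over $[t+1,n_1)$ belong to $\cV$. All other conditions are void. By (v), (vi) and \eqref{noreturn}, we have $f^tX'\subset R^1_f$.

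The points of $Z=[T]_f^3$ are $4$-regular by Lemma \ref{nearby}. Moreover $\diam Z\le16r$, and $\diam f^jZ\le C^\tau\rho\le\varrho$ for $j\le t$. Let $(\gamma_l)$ attain the maximum in Definition \ref{lyapdim}. For $\lambda_l>0$ we have
$$\min\{r,e^{-t\lambda_l}\}\le r^{\gamma_l}e^{-t(1-\gamma_l)\lambda_l}.$$
So Lemma \ref{volume}(a), with $r_1=1$, gives
\begin{equation}\label{past}
\Leb(Z)\le Ce^{\eta N}r^{D^u+d^c+d^s}e^{t(h-\lambda^+)}.
\end{equation}

The points of $F_f^3$ are also $4$-regular, and their measures $\cE_{n_1-t-1}$ belong to $\cV_0$. By Lemma \ref{count}, $F_f^3$ is a union of at most $e^{(n_1-t)(h+\epsilon)}\le e^{(2n-t)h+\eta N}$ sets to which Lemma \ref{volume}(a) applies with $r_0=1$ and $r_1=16r$. Hence
\begin{equation}\label{future}
\Leb(F_f^3)\le Ce^{(2n-t)h+2\eta N}r^{d^u+d^c}e^{-(3n-t)\lambda^+}.
\end{equation}

Let $Q$ satisfy \eqref{decoupled}. Use Lemma \ref{volume}(c) once on $X'$ and once on $Z$. Together with \eqref{past} and \eqref{future}, this gives
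\begin{align*}
\Leb(X'\cap f^{-t}Q)&\le e^{2\eta N+N^{3/4}}\Leb(Z)\Leb(F_f^3)\\
&\le Ce^{N^{3/4}}v\,r^{D^u+d^c}e^{2nh+5\eta N}.
\end{align*}
Note that $t$ has cancelled. There are at most $Ce^{d\sqrt N}$ cells, so these terms add up to at most $\Theta$. Each of the remaining cells, at most $N^{15}$ in number, contributes at most $M_{i+1}$. This proves \eqref{goodstep}.

\emph{Step 5: conclusion.} For any $i$, the $f^{t_i}$-image of a node of level $i$ has diameter at most $C^\tau\rho$. So, after increasing $C$,
\begin{equation}\label{badstep}
M_i\le C^\tau M_{i+1}.
\end{equation}

A node of level $I+1$ has iterates of diameter at most $\varrho$ up to time $n$. By (v), (vi) and Lemma \ref{count}, it is a union of at most $e^{(n_1-n)(h+\epsilon)}$ sets to which Lemma \ref{volume}(a) applies with $a=3n$ and $r_0=r_1=16r$. Since $e^{-nh}\le r^d$, we get
\begin{equation}\label{last}
M_{I+1}\le v\,e^{nh+3\eta N}\le\Theta.
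\end{equation}

Start from \eqref{last}, and use \eqref{goodstep} at the good indices and \eqref{badstep} at the bad ones. There are at most $m/\tau$ bad indices, and $I=O(N^{2/3})$. Therefore
$$\Leb(X)=M_0\le(2N^{15})^{I+1}C^m\Theta\le e^{2\eta N}\Theta.$$
On the other hand, \eqref{box} gives $\Leb(X)\geq e^{-2\eta N}v\,\#E$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main sets} and \ref{main measures}]
Let $\omega,\omega'$ be independent, and let $\mathbb P$ be the law of $\Phi=\phi_\omega\circ\phi_{\omega'}^{-1}$. Given a $C^2$ family, put $g_u=\phi_{\omega'}^{-1}\circ f_u\circ\phi_\omega$. Then
$$g_u=(\phi_{\omega'}^{-1}\circ f_u)\circ\phi_\omega,\qquad g_u^{-1}=(\phi_\omega^{-1}\circ f_u^{-1})\circ\phi_{\omega'}.$$
So Theorem \ref{random} applies to $g_u$ given $\omega'$, and to $g_u^{-1}$ given $\omega$, with uniform bounds. Apply it for all $u$ in an $e^{-2N^3}$-dense subset of $[0,1]^p$ with $O(e^{2pN^3})$ points. The maps $u\mapsto g_u^{\pm1}$ are Lipschitz for the $C^1$ distance, and $\sum_Ne^{2pN^3-N^6}<\infty$. By the Borel--Cantelli lemma, almost surely all the maps $g_u^{\pm1}$, $u\in[0,1]^p$, are $N$-decoupled for all large $N$.

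Theorem \ref{key} and Proposition \ref{criterion}, applied to $g_u$ and to $g_u^{-1}$, now give the conclusions of both theorems for $g_u$. These conclusions are invariant under smooth conjugacy, and $f_u\circ\Phi=\phi_{\omega'}\circ g_u\circ\phi_{\omega'}^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main residual}]
Let $\mathcal U_N$ be the interior in $\Diff^k(M)$ of the set of $N$-decoupled maps. By Theorem \ref{random} with small $\sigma$, the open set $\bigcup_{N\geq N_1}\mathcal U_N$ is dense for every $N_1$. Inversion is a homeomorphism of $\Diff^k(M)$. So for $f$ in a residual set, each of $f$ and $f^{-1}$ is $N$-decoupled for infinitely many $N$. Apply Theorem \ref{key} and Proposition \ref{criterion} to both. The last assertion follows because hyperbolic ergodic measures are exact dimensional \cite{BPS}.
\end{proof}

\section{On some examples}

\subsection{Products}
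Typicality cannot be dropped. Let $A_1,A_2$ be hyperbolic automorphisms of $\mathbb T^2$ with positive exponents $\lambda_1>\lambda_2$. For $f=A_1\times A_2$ and $\mu=\Leb\times\delta_0$ we have $\delta^u=1$, while $D^u=2-\lambda_2/\lambda_1>1$. For $f=A_1\times\operatorname{id}$ on $\mathbb T^3$, the SRB measure $\Leb\times\delta_0$ and its saturated set have dimension $2$, while both formulas give $3$.

Nor can $G_\mu$ replace $G^*_\mu$ in Proposition \ref{upper}. For the Dirac mass at the saddle of a figure-eight attractor, $G_\mu$ contains an open set of the surface, while $D^u+d^c+d^s=1$.

\subsection{Partially hyperbolic systems}
Suppose $d=3$ and $TM=E^{uu}\oplus E^c\oplus E^{ss}$ is a partially hyperbolic splitting into line bundles. This is an open condition, satisfied by the robustly transitive examples of Ma\~n\'e \cite{Mane} on $\mathbb T^3$. Growth along each bundle is a Birkhoff sum of a continuous function, so $G^*_\mu=G_\mu$. Theorem \ref{main sets} then describes the whole saturated set.

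\begin{Cor}
For almost every diffeomorphism of this kind and every ergodic $\mu$ with $h=h_\mu(f)>0$,
$$\dim_HG_\mu=\begin{cases}2+h/\lambda_1&\text{if }\lambda_2\le0,\\ 2+(h-\lambda_2)/\lambda_1&\text{if }0\le\lambda_2\le h,\\ 1+h/\lambda_2&\text{if }\lambda_2\geq h.\end{cases}$$
\end{Cor}

\subsection{Systems with hyperbolic SRB measures}
Some open sets of $C^2$ diffeomorphisms are known to have hyperbolic SRB measures. Examples are the maps with a nonperiodic Axiom A attractor, and the examples of Bonatti and Viana \cite{BV}, which need not be partially hyperbolic. By Corollary \ref{KYcor} and Theorem \ref{main residual}, the ergodic components of these measures satisfy the Kaplan--Yorke formula for almost every map in such an open set, and also on a residual subset of it.

\begin{thebibliography}{99}

\bibitem{BSS} B. B\'ar\'any, K. Simon and A. \'Spiewak, Universal projection theorems with applications to multifractal analysis and the dimension of every ergodic measure on self-conformal sets simultaneously, preprint, 2024.

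\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge Univ. Press, 2007.

\bibitem{BPS} L. Barreira, Ya. Pesin and J. Schmeling, Dimension and product structure of hyperbolic measures, Ann. of Math. 149 (1999).

\bibitem{BV} C. Bonatti and M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly contracting, Israel J. Math. 115 (2000).

\bibitem{Bowen} R. Bowen, Topological entropy for noncompact sets, Trans. Amer. Math. Soc. 184 (1973).

\bibitem{DHT} Y. Dong, X. Hou and X. Tian, Abundance of Smale's horseshoes and ergodic measures via multifractal analysis and various quantitative spectrums, arXiv:2207.02403.

\bibitem{ER} J.-P. Eckmann and D. Ruelle, Ergodic theory of chaos and strange attractors, Rev. Modern Phys. 57 (1985).

\bibitem{Fal} K. Falconer, The Hausdorff dimension of self-affine fractals, Math. Proc. Cambridge Philos. Soc. 103 (1988).

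\bibitem{FKYY} P. Frederickson, J. Kaplan, E. Yorke and J. Yorke, The Liapunov dimension of strange attractors, J. Differential Equations 49 (1983).

\bibitem{GH} M. Gr\"oger and B. Hunt, Coupled skinny baker's maps and the Kaplan--Yorke conjecture, Nonlinearity 26 (2013).

\bibitem{HOY} B. Hunt, E. Ott and J. Yorke, Fractal dimensions of chaotic saddles of dynamical systems, Phys. Rev. E 54 (1996).

\bibitem{HSY} B. Hunt, T. Sauer and J. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{JPS} T. Jordan, M. Pollicott and K. Simon, Hausdorff dimension for randomly perturbed self affine attractors, Comm. Math. Phys. 270 (2007).

\bibitem{KS} B. Kalinin and V. Sadovskaya, On pointwise dimension of non-hyperbolic measures, Ergodic Theory Dynam. Systems 22 (2002).

\bibitem{KH} V. Kaloshin and B. Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I, Ann. of Math. 165 (2007).

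\bibitem{KY} J. Kaplan and J. Yorke, Chaotic behavior of multidimensional difference equations, in Lecture Notes in Math. 730, Springer, 1979.

\bibitem{Led} F. Ledrappier, Some relations between dimension and Lyapounov exponents, Comm. Math. Phys. 81 (1981).

\bibitem{LS} F. Ledrappier and J.-M. Strelcyn, A proof of the estimation from below in Pesin's entropy formula, Ergodic Theory Dynam. Systems 2 (1982).

\bibitem{LY1} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms I, Ann. of Math. 122 (1985), 509--539.

\bibitem{LY2} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms II, Ann. of Math. 122 (1985), 540--574.

\bibitem{LY3} F. Ledrappier and L.-S. Young, Dimension formula for random transformations, Comm. Math. Phys. 117 (1988).

\bibitem{LLST} C. Liang, G. Liao, W. Sun and X. Tian, Saturated sets for nonuniformly hyperbolic systems, arXiv:1110.6091; later titled Variational equalities of entropy in nonuniformly hyperbolic systems.

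\bibitem{LTTY} G. Liao, H. Tao, Y. Tong and J. Yang, Continuity properties of partial entropy, arXiv:2605.13273.

\bibitem{Mane} R. Ma\~n\'e, Contributions to the stability conjecture, Topology 17 (1978).

\bibitem{Manning} A. Manning, A relation between Lyapunov exponents, Hausdorff dimension and entropy, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem{New} S. Newhouse, Continuity properties of entropy, Ann. of Math. 129 (1989).

\bibitem{OW} D. Ornstein and B. Weiss, Entropy and data compression schemes, IEEE Trans. Inform. Theory 39 (1993).

\bibitem{PS} C.-E. Pfister and W. Sullivan, On the topological entropy of saturated sets, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem{Ruelle} D. Ruelle, Ergodic theory of differentiable dynamical systems, Publ. Math. IH\'ES 50 (1979).

\bibitem{Ts1} M. Tsujii, Regular points for ergodic Sinai measures, Trans. Amer. Math. Soc. 328 (1991).

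\bibitem{Ts2} M. Tsujii, Physical measures for partially hyperbolic surface endomorphisms, Acta Math. 194 (2005).

\bibitem{Walters} P. Walters, \emph{An Introduction to Ergodic Theory}, Springer, 1982.

\bibitem{Young} L.-S. Young, Dimension, entropy and Lyapunov exponents, Ergodic Theory Dynam. Systems 2 (1982).

\end{thebibliography}

\end{document}
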